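# Complete ionization of Coulomb systems by a laser field of arbitrary amplitude and frequency

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the hydrogen atom in a linearly polarized monochromatic electric field has no Floquet bound states, for every nonzero amplitude and every frequency. Consequently every initial state ionizes. The same holds for all atoms and ions, for molecules with moving nuclei, for elliptical (non-circular) polarization, and for fields with finitely many harmonics. Threshold quasienergies are included.

## 1. Introduction

Does every solution of

$$i\partial_t\psi=\Big(-\Delta-\frac Z{|x|}+\mathbf E\cdot x\cos\omega t\Big)\psi,\qquad x\in\mathbb R^3,\quad \mathbf E\ne0,$$

eventually leave every bounded region? This is the ionization problem for the AC Stark effect. The obstruction would be a Floquet bound state, that is, an eigenvector of the evolution over one period.

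### Previous results

* **Weak fields.** Yajima [Y], Graffi and Yajima [GY], and Graffi, Grecchi and Silverstone [GGS] showed that bound states turn into resonances. Their widths are positive when a golden-rule coefficient is nonzero and the field is small enough, depending on the state.
* **General spectral theory.** For many-body Coulomb systems, Møller and Skibsted [MS] proved absence of singular continuous spectrum, discreteness of non-threshold eigenvalues, and exponential decay of their eigenfunctions. Skibsted [Sk] recently proved propagation estimates, for regular short-range potentials, on the complement of the point spectrum. Neither result excludes eigenvalues at arbitrary field strength.
* **Arbitrary strength.** Complete ionization is known for model problems. Costin, Lebowitz and Rokhlenko [CLR] treated a delta well of oscillating depth. Costin, Lebowitz and Stucchio [CLS] treated a one-dimensional delta well in a dipole field. Costin, Lebowitz and Tanveer [CLT] treated hydrogen with the dipole term replaced by a radial, compactly supported forcing.

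Some periodically forced models do have Floquet bound states [CCLR]. To my knowledge, the question was open for a Coulomb potential in a dipole field, even for hydrogen.

### The result

Write $x=(x_1,\dots,x_m)\in\mathbb R^m\otimes\mathbb R^3=\mathbb R^d$. Let $\ell_j$ be finitely many pairwise non-parallel unit vectors spanning $\mathbb R^m$, and put $y_j=\sum_k\ell_{jk}x_k\in\mathbb R^3$. Consider

$$H_E(t)=-\Delta+V+\sum_kq_k\,E(t)\cdot x_k,\qquad V=\sum_j\frac{c_j}{|y_j|},$$

where $c_j\in\mathbb R\setminus\{0\}$ and $q\in\mathbb R^m$. We assume that every attractive pair feels the field:

$$c_j<0\ \Longrightarrow\ \ell_j\cdot q\ne0.\tag{1}$$

This covers every atom or ion with a fixed nucleus, where $q=(1,\dots,1)$. It also covers every finite system of point charges of finite masses, in mass-scaled coordinates with the centre of mass removed. There (1) holds because opposite charges have different charge-to-mass ratios.

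The field is

$$E(t)=\operatorname{Re}\Big(\mathbf e\sum_{n=1}^\nu E_ne^{-in\omega t}\Big),\qquad \omega>0,\quad E_n\in\mathbb C,\quad E_\nu\neq0,\quad \mathbf e\in\mathbb C^3,\quad \mathbf e\cdot\mathbf e\ne0.\tag{2}$$

The dot product is bilinear, so the last condition excludes only circular polarization.

**Theorem.** *Assume (1) and (2), and let $U_E(t,s)$ be the propagator of $H_E(t)$.*

1. *The operator $U_E(2\pi/\omega,0)$ has no eigenvalues. Its spectrum is purely absolutely continuous.*
2. *For every $\psi\in L^2(\mathbb R^d)$ and every $R<\infty$,*
$$\lim_{t\to\infty}\int_{|x|\le R}|U_E(t,0)\psi|^2\,dx=0 .$$

What is new is the absence of eigenvalues, and hence unconditional ionization. Spin and statistics can be added by restricting to invariant subspaces. For $m\ge2$, statement 2 says that the system breaks up, not that all particles separate. We obtain no decay rate, and we do not treat circular polarization or several clamped nuclei.

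### Method

The key idea comes from [CLR]. The Fourier modes of a bound state satisfy a recurrence. One shows that all sufficiently high open channels vanish, and the recurrence then forces every mode to vanish.

In [CLR] the first step follows from a flux identity. Here it needs a different argument. A bound state is neither incoming nor outgoing, so it admits complex dilations in both directions. We continue it analytically in the dilation parameter and in $z=e^{-it}$ *simultaneously*, along curves on which the leading field term stays skew-adjoint. Beyond dilation angle $\pi/4$ the equation is dissipative, which gives polynomial bounds. The remaining sector is exactly critical for the Phragmén–Lindelöf principle, and a virial commutator supplies the missing strict inequality (Section 3). Section 4 justifies the dilations, including at thresholds, by induction over subsystems.

Phragmén–Lindelöf in the variable $z$ was used in [CLS]. The dilation framework is that of [BC, Y, GGS]. Excluding embedded eigenvalues through large dilation angles goes back, for static Hamiltonians, to Balslev and to Simon [Si].

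## 2. Preliminaries

Put $p=-i\nabla$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. Inner products are antilinear in the first entry. We often use Hardy's inequality, $\||y|^{-1}f\|\le\frac2{n-2}\|\nabla_yf\|$ for $y\in\mathbb R^n$, $n\ge3$. In particular $\|Vf\|\le C\|pf\|$.

**Gauge.** By scaling, take $\omega=1$. Let $\mathcal R(\varphi)$ be rotation about the third axis, acting on each factor $\mathbb R^3$. After normalizing $\mathbf e\cdot\mathbf e=1$ and rotating coordinates,

$$\mathbf e=(\cosh\gamma_0,\,i\sinh\gamma_0,\,0)=\mathcal R(i\gamma_0)e_1,\qquad\gamma_0\in\mathbb R.$$

Let $A(t)$ be the mean-zero primitive of $q\otimes E(t)$. The substitution $\psi_E=\exp(-iA\cdot x-i\int_0^t|A|^2)\psi$ replaces $H_E$ by

$$H(t)=p^2+V+\beta(t)\cdot p,\qquad \beta=-2A=q\otimes\big(\mathbf eP(e^{-it})+\bar{\mathbf e}\bar P(e^{it})\big).\tag{3}$$

Here $P$ is a polynomial of degree $\nu$ with $P(0)=0$, and $\bar P$ has the conjugate coefficients. By Kato's theorem [RS, Theorem X.70], $H(t)$ has a unitary propagator $U(t,s)$ preserving $H^2$. As usual, $U_E$ is defined through this substitution. It suffices to prove the theorem for $U$.

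**Floquet operator.** Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, with normalized measure, and

$$\mathcal K=L^2(\mathbb T;L^2),\qquad\mathcal D=H^1(\mathbb T;L^2)\cap L^2(\mathbb T;H^2).$$

Fourier modes are defined by $u=\sum u_ne^{-int}$. The self-adjoint operator $K=-i\partial_t+H(t)$ is defined by

$$(e^{-isK}u)(t)=U(t,t-s)u(t-s).$$

This group preserves $C^1(\mathbb T;L^2)\cap C(\mathbb T;H^2)$, so $\mathcal D$ is a core for $K$. Also $e^{-2\pi iK}$ is unitarily equivalent to $1\otimes U(2\pi,0)$.

**Deformation.** Define commuting self-adjoint operators $D$ and $L$ by

$$e^{i\theta D}f(x)=e^{d\theta/2}f(e^\theta x),\qquad e^{i\varphi L}f(x)=f(\mathcal R(\varphi)x).$$

For real $\theta,\varphi$, conjugating $K$ by $e^{i\theta D+i\varphi L}$ gives

$$K(\theta,\varphi)=-i\partial_t+e^{-2\theta}p^2+e^{-\theta}\big(V+(\mathcal R(-\varphi)\beta(t))\cdot p\big).$$

Let $0<|\operatorname{Im}\theta|<\pi/2$ and $\varphi\in\mathbb C$. Then

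$$|e^{-2\theta}k^2-n|\ge c_\theta(k^2+|n|)\qquad(k\in\mathbb R^d,\ n\in\mathbb Z),\tag{4}$$

and the remaining terms have relative bound zero. So $K(\theta,\varphi)$ is a holomorphic family of closed operators on $\mathcal D$, with adjoint $K(\bar\theta,\bar\varphi)$.

For $\gamma\in\mathbb R$ and $\eta=e^{-i\pi/3}$, put

$$\widetilde K=K(i\pi/3,i\gamma)=-i\partial_t+\eta^2p^2+\eta V+b(t)\cdot p,\qquad W=e^{-\pi D/3-\gamma L}.$$

Here $b(t)=\sum_{0<|n|\le\nu}b_ne^{-int}$, and

$$\operatorname{Im}\langle u,\widetilde Ku\rangle\le-\tfrac12\|pu\|^2+C\|u\|^2.\tag{5}$$

Let $\mathcal A\subset\mathcal K$ be the dense space of vectors with compact joint spectral support for $(D,L)$. It is a core for $W^{\pm1}$.

The antiunitary map $(Tu)(t,x)=\overline{u(-t,x)}$ preserves $\mathcal A$. The operator $T\widetilde K^*T$ is $\widetilde K$ with $\beta(t)$ replaced by $-\beta(-t)$, which again has the form (3). We call this *time reversal*.

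**Lemma 1.** *For $f,g\in\mathcal A$ and $\operatorname{Im}\zeta$ sufficiently large,*

$$\langle f,(\widetilde K-\zeta)^{-1}g\rangle=\langle Wf,(K-\zeta)^{-1}W^{-1}g\rangle.\tag{6}$$

*Proof.* Put $\Gamma=\pi D/3+\gamma L$ and $K^\sigma=K(\pi\sigma/3,\gamma\sigma)$. For $0<y\le1$,

$$\operatorname{Im}\langle u,K^{iy}u\rangle\le-\sin(2\pi y/3)\|pu\|^2+Cy\|pu\|\|u\|\le C'\|u\|^2 .$$

Changing $\operatorname{Re}\sigma$ is a unitary conjugation. Hence $\|(K^\sigma-\zeta)^{-1}\|\le1$ when $\operatorname{Im}\zeta\ge C'+1$ and $0\le\operatorname{Im}\sigma\le1$. Since $\mathcal D$ is a common core, these resolvents are strongly continuous on the closed strip.

The function $\langle e^{i\bar\sigma\Gamma}f,(K^\sigma-\zeta)^{-1}e^{i\sigma\Gamma}g\rangle$ is therefore continuous on the strip, holomorphic inside, and constant on $\mathbb R$. So it is constant. Compare $\sigma=i$ with $\sigma=0$. ∎

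**Lemma 2.** *For $f\in H^2(\mathbb R^d)$, $r>0$ and every $\mu\in\mathbb R$,*

$$\big\|1_{|y_j|\le r}\,|y_j|^{-1}f\big\|^2\le2r\big(\|(p^2-\mu)f\|^2+\|pf\|^2\big).$$

*Proof.* We have

$$\int_{\mathbb R^3}\frac{dk}{(k^2-\mu)^2+k^2}=4\pi\int_0^\infty\frac{ds}{(s-\mu/s)^2+1}\le4\pi^2.$$

For $\mu>0$ this follows by substituting $s-\mu/s$, and for $\mu\le0$ by comparison with $\mu=0$. When $d=3$, Cauchy–Schwarz gives $\|f\|_\infty^2\le(2\pi)^{-1}(\|(p^2-\mu)f\|^2+\|pf\|^2)$, which proves the claim.

In general, complete $y_j$ to orthonormal coordinates and Fourier transform the other variables, with dual variable $\xi$. Then apply the three-dimensional estimate with $\mu-\xi^2$. ∎

## 3. An eigenfunction cannot be dilated in both directions

**Proposition 3.** *Let $\lambda\in\mathbb R$, $a\in\mathbb R^d\setminus\{0\}$, $a'\in\mathbb C^d$, and*

$$K_\theta=-i\partial_t+e^{-2\theta}p^2+e^{-\theta}\big(V+P(e^{-it})\,a\cdot p+\bar P(e^{it})\,a'\cdot p\big).$$

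*Suppose $\phi\in\mathcal K$ is in the domain of both $e^{\mp\pi D/3}$. Suppose also that $\phi^\pm=e^{\mp\pi D/3}\phi$ belong to $\mathcal D$ and satisfy $K_{\pm i\pi/3}\phi^\pm=\lambda\phi^\pm$. Then $\phi=0$.*

### Step 1. The generating function has finite order

By (4), the equation for the $n$th mode gives

$$\|(p^2+|n|)\phi_n^\pm\|\le C\max_{|k-n|\le\nu}\|\phi^\pm_k\|_{H^1}.$$

So the finite numbers $\delta_n=\sup_{|k|\ge n}\|\phi_k^\pm\|_{H^1}$ satisfy $\delta_n\le Cn^{-1/2}\delta_{n-\nu}$ for $n\ge\nu$. Iteration gives

$$\|\phi_n^\pm\|_{H^2}\le C^{|n|+1}(|n|!)^{-1/(2\nu)}.\tag{7}$$

The functions $\phi_n(\theta)=e^{i\theta D}\phi_n$ are bounded and continuous in $L^2$ on $|\operatorname{Im}\theta|\le\pi/3$, and holomorphic inside. For a Schwartz function $f$, the function $e^{-2\theta}\langle p^2f,\phi_n(\theta)\rangle$ grows at most exponentially. On the edges it is bounded by $\|f\|\|p^2\phi_n^\pm\|$. By the three lines theorem, (7) holds for $\phi_n(i\alpha)$, uniformly in $|\alpha|\le\pi/3$.

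The mode equations for $K_\theta$ hold on the edges. Testing against $f$ shows that they hold throughout the strip. Therefore

$$\Phi(\theta,z)=\sum_{n\in\mathbb Z}\phi_n(\theta)z^n$$

is holomorphic with values in $H^2$ for $|\operatorname{Im}\theta|<\pi/3$ and $z\ne0$. It satisfies

$$z\partial_z\Phi=\Big[e^{-2\theta}p^2-\lambda+e^{-\theta}\big(V+P(z)\,a\cdot p+\bar P(1/z)\,a'\cdot p\big)\Big]\Phi,\tag{8}$$

$$\|\Phi(i\alpha,z)\|\le C\exp(C|z|^{2\nu})\qquad(|z|\ge1).\tag{9}$$

### Step 2. Coupling complex time to the dilation

Let $G$ be the polynomial with $G(0)=0$ and $izG'(z)=P(z)$. Write $s=\tau+i\alpha$. For $\tau\ge\tau_0$, with $\tau_0$ large, the equations $G(z)=\pm e^s$ have $2\nu$ holomorphic solutions $z(s)$. Fix one, and put $\kappa=z'/z=G(z)/(zG'(z))$. Then

$$|z|^\nu\asymp e^\tau,\qquad \kappa P(z)=\pm ie^s,\qquad\kappa\to1/\nu\quad(\tau\to\infty),$$

uniformly in $\alpha$. For $|\alpha|<\pi/3$ define

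$$F(s)=\Phi(s,z(s)),\qquad\Psi=e^{-i\tau D}F=\Phi(i\alpha,z(s)),\qquad u=\log\|F\|=\log\|\Psi\|.$$

The function $F$ is holomorphic, and $u\le Ce^{2\tau}$ by (9). Write $\kappa e^{-2i\alpha}=\kappa_1+i\kappa_2$ with $\kappa_1,\kappa_2$ real. Equation (8) becomes

$$\partial_\tau\Psi=\big((\kappa_1+i\kappa_2)p^2\pm ie^\tau a\cdot p+B\big)\Psi,\tag{10}$$

where

$$\|B\Psi\|\le C\big(\|V\Psi\|+\|\Psi\|+e^{-\tau/\nu}\|p\Psi\|\big).$$

Since $a$ is real, the large term $ie^\tau a\cdot p$ is skew-adjoint. Hence

$$\tfrac12\partial_\tau\|\Psi\|^2\le\kappa_1\|p\Psi\|^2+C\|\Psi\|\big(\|p\Psi\|+\|\Psi\|\big).\tag{11}$$

### Step 3. A strict subharmonicity estimate

Let $\Delta_s=\partial_\tau^2+\partial_\alpha^2$. Since $F$ is holomorphic, wherever $F\neq0$ we have

$$\Delta_su=2\,\frac{\|F'\|^2\|F\|^2-|\langle F,F'\rangle|^2}{\|F\|^4}=2\min_{\mu\in\mathbb C}\frac{\|F'-\mu F\|^2}{\|F\|^2}\ge0.\tag{12}$$

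By (10), $e^{-i\tau D}(F'-\mu F)=(X_1+iX_2+B)\Psi$, where

$$X_1=\kappa_1p^2-\operatorname{Re}\mu,\qquad X_2=D+\kappa_2p^2\pm e^\tau a\cdot p-\operatorname{Im}\mu .$$

The only term of $X_2$ that fails to commute with $X_1$ is $D$. The map $\theta\mapsto e^{i\theta D}\Psi$ is differentiable in $H^2$, so

$$2\operatorname{Re}\langle p^2\Psi,iD\Psi\rangle=\frac d{d\theta}\Big|_{\theta=0}\|pe^{i\theta D}\Psi\|^2=2\|p\Psi\|^2.$$

Consequently

$$\|(X_1+iX_2)\Psi\|^2=\|X_1\Psi\|^2+\|X_2\Psi\|^2+2\kappa_1\|p\Psi\|^2.$$

Now let $|\alpha|\le\pi/6$. For large $\tau_0$ we have $\kappa_1\ge1/(3\nu)$. Thus $\|(X_1+iX_2)\Psi\|\ge N/(3\nu)$, where

$$N^2=\|(p^2-\kappa_1^{-1}\operatorname{Re}\mu)\Psi\|^2+\|p\Psi\|^2.$$

Apply Lemma 2 with $r$ small, and increase $\tau_0$. This gives $\|B\Psi\|\le N/(6\nu)+C\|\Psi\|$, uniformly in $\mu$. Hence

$$\|F'-\mu F\|\ge\frac{\|p\Psi\|}{6\nu}-C\|\Psi\|.$$

By (12), $\Delta_su\ge c\|p\Psi\|^2/\|\Psi\|^2-C$. By (11), $\partial_\tau u\le C(1+\|p\Psi\|^2/\|\Psi\|^2)$. So there are $c_0,M_0>0$ with $\Delta_su\ge c_0(\partial_\tau u-M_0)$ for $|\alpha|\le\pi/6$.

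Choose a continuous even function $0\le\chi\le c_0$, supported in $[-\pi/6,\pi/6]$, with $\chi(0)>0$. Since also $\Delta_su\ge0$, we obtain

$$\Delta_su\ge\chi(\alpha)(\partial_\tau u-M_0)\qquad(\tau\ge\tau_0,\ |\alpha|<\pi/3,\ F\ne0).\tag{13}$$

### Step 4. Polynomial growth

Let $Y$ be the even solution of

$$Y''+(\rho^2+\rho-2-\rho\chi)Y=0,\qquad Y(0)=1.$$

For $\rho=2$ it satisfies

$$Y(\alpha)=\cos2\alpha+\int_0^\alpha\sin(2\alpha-2\alpha')\chi(\alpha')Y(\alpha')\,d\alpha'.$$

So it has no first zero in $[0,\pi/4]$, including the endpoint. By continuous dependence, we can fix $\rho>2$ and $\alpha_1\in(\pi/4,\pi/3)$ such that $Y>0$ on $[-\alpha_1,\alpha_1]$.

On the lines $\alpha=\pm\alpha_1$ we have $\kappa_1\to\nu^{-1}\cos2\alpha_1<0$. After increasing $\tau_0$, (11) and Gronwall's inequality give constants $M\ge M_0$ and $C_1$ such that

$$u\le M\tau+C_1\tag{14}$$

on the boundary of the half-strip $\tau\ge\tau_0$, $|\alpha|\le\alpha_1$.

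For $\epsilon>0$, consider the upper semicontinuous function $u-M\tau-C_1-\epsilon e^{\rho\tau}Y$. It tends to $-\infty$ as $\tau\to\infty$, because $\rho>2$. If it were positive somewhere, it would have a positive interior maximum. There $F\ne0$ and $\partial_\tau u=M+\epsilon\rho e^{\rho\tau}Y$, while

$$\Delta_su\le\epsilon e^{\rho\tau}(Y''+\rho^2Y)<\epsilon\rho\chi e^{\rho\tau}Y\le\chi(\partial_\tau u-M_0).$$

This contradicts (13). Letting $\epsilon\to0$ proves (14) on the whole half-strip. We may use the same constants for all $2\nu$ branches $z(s)$.

### Step 5. The high channels vanish, and then all channels do

Let $f\in L^2$ have compact spectral support for $D$, and put

$$\Phi_f(z)=\sum_n\langle f,\phi_n\rangle z^n=\langle e^{\alpha D}f,\Phi(i\alpha,z)\rangle .$$

Fix an integer $M'\ge\nu M$; it does not depend on $f$. By (14), $z^{-M'}\Phi_f(z)$ is bounded on the set of large $z$ for which $\arg G(z)$ is within $\alpha_1$ of $\pi\mathbb Z$.

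We have $\arg G(z)=\nu\arg z+\text{const}+o(1)$ and $\alpha_1>\pi/4$. So the other large $z$ lie in $2\nu$ sectors of opening strictly less than $\pi/(2\nu)$, on whose sides $z^{-M'}\Phi_f$ is bounded. By (9) and Phragmén–Lindelöf, it is bounded in these sectors too.

Its singularity at infinity is therefore removable, and $\langle f,\phi_n\rangle=0$ for $n>M'$. By density, $\phi_n=0$ for $n>M'$.

If $\phi\ne0$, let $n$ be the largest index with $\phi_n\ne0$. The coefficient of $z^{n+\nu}$ in (8), at $\theta=0$, gives $a\cdot p\,\phi_n=0$. This has no nonzero solution in $L^2$. ∎

## 4. Absence of eigenvalues

Put

$$\Omega=\{\operatorname{Im}\zeta\ge0\}\setminus\mathbb Z,\qquad\Sigma=\{\zeta\ne0:\ \pi/3\le\arg\zeta\le\pi/2\}.$$

**Proposition 4.** *For every system satisfying (1), every $\beta$ of the form (3), and every $\gamma\in\mathbb R$:*

* *(i) $K$ has no eigenvalues.*
* *(ii) $\widetilde K-\zeta$ is invertible for $\zeta\in\Omega$, and (6) holds whenever $\operatorname{Im}\zeta>0$.*
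* *(iii) $\|\langle x\rangle^{-2}u\|\le C\|(\widetilde K-\zeta)u\|$, uniformly for $u\in\mathcal D$ and $\zeta\in\Sigma$.*

We use induction on $m$. Throughout this section, assume the proposition in all smaller positive dimensions. For $m=1$ nothing is assumed.

### 4.1 Subsystems

A *flat* is a subspace $S\subset\mathbb R^m$ spanned by some of the $\ell_j$; we allow $S=0$. Let $x^S$ be the projection of $x$ on $S\otimes\mathbb R^3$. Define $\widetilde K_S$ by deleting from $\widetilde K$ the potentials with $\ell_j\notin S$. Thus $\widetilde K_0$ has no potential.

**Lemma 5.** *For a flat $S\ne\mathbb R^m$ and $u\in\mathcal D$,*

$$\|u\|\le C_\zeta\|(\widetilde K_S-\zeta)u\|\qquad(\zeta\in\Omega),\tag{15}$$

$$\|\langle x^S\rangle^{-2}u\|\le C\|(\widetilde K_S-\zeta)u\|\qquad(\zeta\in\Sigma,\ S\neq0),\tag{16}$$

$$\|p^2u\|\le C\|(\widetilde K_0-\zeta)u\|\qquad(\zeta\in\Sigma).\tag{17}$$

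*Proof.* Fourier transform the variables orthogonal to $S\otimes\mathbb R^3$. The fibre of $\widetilde K_S-\zeta$ at momentum $\xi$ is

$$\widetilde K^S+\eta^2\xi^2+b(t)\cdot\xi-\zeta.$$

Here $\widetilde K^S$ is the deformed operator of the subsystem on $S\otimes\mathbb R^3$, with $q$ projected on $S$. That subsystem satisfies (1). For $S=0$ we have $\widetilde K^0=-i\partial_t$.

For $|\xi|$ above a fixed constant, the analogue of (5) bounds the fibre below by $\xi^2/4$. For the remaining $\xi$, conjugate by $\exp(i\int_0^tb\cdot\xi)$. This scalar function is periodic, and it and its inverse are uniformly bounded. Since $-\eta^2=\bar\eta$, the fibre becomes $\widetilde K^S-(\zeta+\bar\eta\xi^2)$.

Both $\Omega$ and $\Sigma$ are stable under adding $\bar\eta\xi^2$. For $S\ne0$, (15) and (16) now follow from (ii) and (iii) for the subsystem. For $S=0$, use that $-i\partial_t$ is self-adjoint with spectrum $\mathbb Z$, and that $\operatorname{Im}(\zeta+\bar\eta\xi^2)\ge\xi^2/2$. ∎

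### 4.2 Compactness, including at the threshold

**Lemma 6.** *Let $u^{(k)}\in\mathcal D$ tend weakly to zero in $\mathcal K$. Assume one of the following:*

* *(a) $\zeta_k=\zeta\in\Omega$ is fixed, and $w_k=1$.*
* *(b) $\zeta_k\in\Sigma$, $\zeta_k\to0$, and $w_k=(\langle x\rangle^{-2}+|\zeta_k|)^{-1/2}$.*

*If $\|w_k^2(\widetilde K-\zeta_k)u^{(k)}\|\to0$, then $\|u^{(k)}\|\to0$.*

*Proof.* We suppress $k$. Bounds and limits refer to the norm of $\mathcal K$ along the sequence. Put

$$f=(\widetilde K-\zeta)u,\qquad v=wu,\qquad h=\nabla\log w,\qquad\tilde p=wpw^{-1}=p+ih.$$

For large $k$ we have $\frac12\le w\le\langle x\rangle$, $|h|\le\langle x\rangle^{-1}$ and $|\nabla h|\le C\langle x\rangle^{-2}$. Each $w$ is bounded, so $v\in\mathcal D$.

Suppose that $\|u\|\ge c>0$ along a subsequence. In case (b), Hardy's inequality gives

$$\|u\|^2=\|\langle x\rangle^{-1}v\|^2+|\zeta|\|v\|^2\le4\big(\|pv\|^2+|\zeta|\|v\|^2\big).$$

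Dividing $u$ by numbers bounded away from zero preserves the hypotheses. So in case (b) we may instead normalize

$$\|pv\|^2+|\zeta|\|v\|^2=1,\tag{18}$$

and seek a contradiction with (18).

In both cases $u$ is bounded in $\mathcal D$. By Rellich's theorem, $v$ and $\nabla v$ tend to zero on bounded sets. Also $\nabla v$ and $\langle x\rangle^{-1}v$ are bounded. Hence $(\tilde p^2-p^2)v\to0$. The equation for $v$ is

$$(-i\partial_t+\eta^2\tilde p^2+\eta V+b\cdot\tilde p-\zeta)v=wf,\tag{19}$$

and so

$$(\widetilde K-\zeta)v=-i(b\cdot h)v+o(1).\tag{20}$$

By Hardy's inequality and (4), $\partial_tv$ and $p^2v$ are bounded.

We will use the following consequence of Lemma 2, obtained by splitting into small, intermediate and large $|y_j|$.

(∗) If a sequence is bounded in $L^2(\mathbb T;H^2)$ and tends to zero on every tube $|y_j|\le R$, then its product with $|y_j|^{-1}$ tends to zero.

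**Step 1. For every flat $S\ne0$ and every $R$, $v\to0$ on $\{|x^S|\le R\}$.**

This is known for $S=\mathbb R^m$. Assume it for all flats strictly containing $S$. Take $\chi_0\in C_c^\infty(\mathbb R)$ equal to $1$ near $0$, and set $J=\chi_0(\delta\log\langle x^S\rangle)$. For small $\delta$ we have $J=1$ on $|x^S|\le R$, and

$$|\nabla J|+|\Delta J|\le C\delta\langle x^S\rangle^{-1}.$$

By Hardy's inequality in $x^S$, we have $\|[\widetilde K_0,J]v\|\le C\delta$. For the same reason, $Jv$ is bounded in $L^2(\mathbb T;H^2)$ when $\delta$ is fixed.

If $\ell_j\notin S$, the claim for $S+\mathbb R\ell_j$ and (∗) give $|y_j|^{-1}Jv\to0$. Also $hJv\to0$. By (20),

$$\limsup\|(\widetilde K_S-\zeta)Jv\|\le C\delta,$$

with $C$ independent of $\delta$. Now (15) or (16) gives $\limsup\|1_{|x^S|\le R}v\|\le C\langle R\rangle^2\delta$. Let $\delta\to0$.

In case (a), Step 1 and (∗) give $Vu\to0$. Then (15) with $S=0$ gives $u\to0$, a contradiction. From now on we are in case (b).

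**Step 2. $p^2v\to0$.**

Apply Step 1 with $S=\mathbb R\ell_j$. Interpolation and (∗), applied after a cutoff in $y_j$, show that $\nabla v$ and $|y_j|^{-1}v$ tend to zero on every tube $|y_j|\le R$. Both are globally bounded, so

$$\langle y_j\rangle^{-1}\big(|\nabla v|+|y_j|^{-1}|v|\big)\to0 .$$

Let $V_1=\sum c_j\langle y_j\rangle^{-1}$. It follows that $(V-V_1)v$, $\nabla(V_1v)$ and $\nabla(hv)$ all tend to zero.

With $\mathfrak m=\min(1,|p|)$, equation (20) now gives $(\widetilde K_0-\zeta)\mathfrak mv\to0$. By (17), $p^2\mathfrak mv\to0$. For $0<\delta<1$ we have $\|p^2v\|\le\delta\|pv\|+\delta^{-1}\|p^2\mathfrak mv\|$, which proves the claim.

**Step 3. The field cancels in the zero mode.**

Let $v'=v-v_0$, where $v_0$ is the time average. Since $\partial_tv$ is bounded, so is $v'$. Hence $\|pv'\|^2\le\|v'\|\|p^2v\|\to0$. It follows that $\tilde pv'$, $\tilde p^2v'$ and $Vv'$ tend to zero, and that

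$$\|pv_0\|^2+|\zeta|\|v_0\|^2\to1.\tag{21}$$

Put $B_n=b_n\cdot\tilde p$. These operators commute. The modes of (19) read

$$v_n=n^{-1}B_nv_0+o(1)\qquad(0<|n|\le\nu),$$

$$(\eta^2\tilde p^2+\eta V-\zeta)v_0+\sum_{0<|n|\le\nu}B_{-n}v_n=wf_0.$$

Pair the last equation with $v_0$. The right side contributes at most $\|u\|\|w^2f\|\to0$. Since $B_{-n}^*v_0$ is bounded, the sum contributes

$$\sum_{0<|n|\le\nu}n^{-1}\langle v_0,B_{-n}B_nv_0\rangle+o(1)=o(1),$$

because the terms $n$ and $-n$ cancel. Therefore

$$\langle v_0,(\eta\tilde p^2+V-\bar\eta\zeta)v_0\rangle\to0.\tag{22}$$

Here

$$\langle v_0,\tilde p^2v_0\rangle=\|pv_0\|^2-\|hv_0\|^2+2i\operatorname{Re}\langle pv_0,hv_0\rangle .$$

We claim that $\|hv_0\|\le\frac12\|pv_0\|+o(1)$. For $m\ge2$ this is Hardy's inequality, since $d\ge6$. For $m=1$ we have $V=c_1/|x|$ with $c_1\neq0$, so (22) shows that $|x|^{-1/2}v_0$ is bounded. Since $v_0\to0$ locally, this gives $hv_0\to0$.

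Finally, $V$ is real and $\operatorname{Im}(\bar\eta\zeta)\ge|\zeta|/2$ on $\Sigma$. So minus the imaginary part of the expression in (22) is at least

$$\Big(\frac{3\sqrt3}8-\frac12\Big)\|pv_0\|^2+\frac{|\zeta|}2\|v_0\|^2-o(1).$$

By (21) this is at least $\frac18-o(1)$, contradicting (22). ∎

### 4.3 Proof of Proposition 4

**The upper half-plane.** By Lemma 6(a), $\widetilde K-\zeta$ has finite-dimensional kernel and closed range for $\zeta\in\Omega$. The set $\Omega$ is connected and contains points of invertibility. By stability of the semi-Fredholm index [K, §IV.5], $\widetilde K-\zeta$ is Fredholm of index zero on $\Omega$.

Its inverse is therefore meromorphic in $\operatorname{Im}\zeta>0$, and (6) extends analytically. The right side of (6) has no poles there, and $\mathcal A$ is dense. So the inverse has no poles there either.

**Eigenvectors can be deformed.** Fix $\lambda\in\mathbb R$, and let $\Pi$ be the orthogonal projection onto $\ker(K-\lambda)$. If $\lambda\in\mathbb Z$, conjugation by $e^{i\lambda t}$ reduces us to $\lambda=0$. Put

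$$Q_\epsilon=-i\epsilon(\widetilde K-\lambda-i\epsilon)^{-1}.$$

By (6) and the spectral theorem,

$$\lim_{\epsilon\downarrow0}\langle f,Q_\epsilon g\rangle=\langle Wf,\Pi W^{-1}g\rangle\qquad(f,g\in\mathcal A).\tag{23}$$

For each $g\in\mathcal A$, the vectors $Q_\epsilon g$ stay bounded as $\epsilon\downarrow0$. Otherwise, along a sequence, the unit vectors $u=Q_\epsilon g/\|Q_\epsilon g\|$ tend weakly to zero by (23), and satisfy $\|(\widetilde K-\lambda-i\epsilon)u\|=o(\epsilon)$. If $\lambda\notin\mathbb Z$, this contradicts Lemma 6(a). If $\lambda=0$, it contradicts Lemma 6(b) with $\zeta=i\epsilon$, because $w^2\le1/\epsilon$. By time reversal, $Q_\epsilon^*g$ also stays bounded.

Thus $Q_\epsilon Wg$ has a weak limit $u$, and $\langle f,u\rangle=\langle Wf,\Pi g\rangle$ for all $f\in\mathcal A$. So $\Pi g$ is in the domain of $W$, with $W\Pi g=u$. Moreover

$$(\widetilde K-\lambda)Q_\epsilon Wg=i\epsilon(Q_\epsilon-1)Wg\to0,$$

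and the graph of $\widetilde K$ is weakly closed. The same reasoning applies to $Q_\epsilon^*W^{-1}g$. Hence, for every $\gamma$ and every $g\in\mathcal A$,

$$W\Pi g\in\ker(\widetilde K-\lambda),\qquad W^{-1}\Pi g\in\ker(\widetilde K^*-\lambda).\tag{24}$$

**Proof of (i).** Suppose $q\ne0$. Use the first relation in (24) with $\gamma=\gamma_0$, and the second with $\gamma=-\gamma_0$. By the joint spectral theorem, $\phi=e^{-\gamma_0L}\Pi g$ is well defined, and

$$e^{\mp\pi D/3}\phi\in\ker\big(K(\pm i\pi/3,i\gamma_0)-\lambda\big).$$

Since $\mathcal R(-i\gamma_0)\mathbf e=e_1$, Proposition 3 applies with $a=q\otimes e_1$ and $a'=q\otimes\mathcal R(-i\gamma_0)\bar{\mathbf e}$. Thus $\Pi g=0$.

If $q=0$, then $b=0$, and $V\ge0$ by (1). So $\operatorname{Im}\langle u,\widetilde Ku\rangle\le-\frac{\sqrt3}2\|pu\|^2$, and (24) again gives $\Pi g=0$. In both cases $\Pi=0$ by density.

**Proof of (ii).** Now (23) shows that $Q_\epsilon^*f\to0$ weakly for $f\in\mathcal A$. If $\widetilde Ku=\lambda u$, then $Q_\epsilon u=u$, so $\langle f,u\rangle=\langle Q_\epsilon^*f,u\rangle\to0$. Hence $\ker(\widetilde K-\lambda)=0$ for every real $\lambda$, including the integers. Since the index is zero on $\Omega$, (ii) follows.

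**Proof of (iii).** With $w=(\langle x\rangle^{-2}+|\zeta|)^{-1/2}$, we claim that

$$\|u\|\le C\|w^2(\widetilde K-\zeta)u\|$$

for all small $\zeta\in\Sigma$. If not, there are $\zeta_k\to0$ and unit vectors for which the norm on the right tends to zero. Every weak limit of these vectors lies in $\ker\widetilde K=0$. This contradicts Lemma 6(b).

Since $w\le\langle x\rangle$, we get $\|(\widetilde K-\zeta)^{-1}\langle x\rangle^{-2}\|\le C$. Apply this to $T\widetilde K^*T$ and take adjoints. The result is $\|\langle x\rangle^{-2}(\widetilde K-\zeta)^{-1}\|\le C$ for small $\zeta\in\Sigma$. On the rest of $\Sigma$ the resolvent is bounded, by (ii) and (5). This completes the induction. ∎

## 5. Proof of the theorem

**The spectrum.** By Proposition 4(ii), for $g\in\mathcal A$ the function $\langle g,(K-\zeta)^{-1}g\rangle$ extends continuously to $\mathbb R\setminus\mathbb Z$. So the spectral measure of $g$ is absolutely continuous there. By Proposition 4(i), it has no atoms at the integers. Hence $K$, and therefore $U(2\pi,0)$, has purely absolutely continuous spectrum. This proves statement 1.

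Let $\psi(t)=U(t,0)\psi$ with $\|\psi\|=1$, and let $\chi\in C_c^\infty(\mathbb R^d)$ be real. By the Riemann–Lebesgue lemma and periodicity, $\psi(t)\to0$ weakly. By compactness,

$$1(|p|\le\Lambda)\chi\psi(t)\to0\qquad\text{for every }\Lambda.\tag{25}$$

It remains to control large momenta.

**The state becomes outgoing.** Take $\gamma=0$ and $\Theta=1(D\le0)$. Then $\Theta W^{-1}$ is bounded. For $g\in\mathcal A$, (6) gives

$$\Theta(K-\zeta)^{-1}g=\Theta W^{-1}(\widetilde K-\zeta)^{-1}Wg.$$

Let $\varphi\in C_c^\infty(\mathbb R\setminus\mathbb Z)$. Writing $\varphi(K)=\varphi(\lambda)+(\varphi(K)-\varphi(\lambda))$, we obtain

$$\sup_{0<\epsilon<1}\|\Theta(K-\lambda-i\epsilon)^{-1}\varphi(K)g\|\le C(1+|\lambda|)^{-1}.$$

By Plancherel's theorem, $\int_0^\infty\|\Theta e^{-isK}\varphi(K)g\|^2ds<\infty$. The integrand is uniformly continuous, so it tends to zero. By density, $\Theta e^{-isK}\to0$ strongly.

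Apply this at $s=2\pi n$ to the vector $\psi(\cdot)|_{[0,2\pi)}\in\mathcal K$. We find times $s_n\in[2\pi n,2\pi(n+1)]$ with

$$\|\Theta\psi(s_n)\|\to0.\tag{26}$$

**Outgoing states do not return at high momentum.** Let $2\pi\le t-s\le6\pi$. On compactly supported $H^2$ functions we have

$$U(t,s)DU(s,t)=D-\int_s^tU(t,r)\big(2H(r)-V-\beta(r)\cdot p\big)U(r,t)\,dr .$$

To justify this virial identity, replace $D$ by $(e^{i\theta D}-1)/(i\theta)$ and let $\theta\to0$.

The weak derivative of $U(t,r)H(r)U(r,t)$ in $r$ is $U(t,r)(\beta'(r)\cdot p)U(r,t)$. By Gronwall's inequality, $U(r,t)$ is uniformly bounded on $H^1$ for $|r-t|\le6\pi$. Together these facts give, for $f\in H^2$,

$$\big\|\big(DU(s,t)\chi+2(t-s)U(s,t)\chi p^2\big)f\big\|\le C\|f\|_{H^1}.$$

So $X=(1-\Theta)U(s,t)\chi$ satisfies

$$\big\|\big(|D|X+2(t-s)Xp^2\big)f\big\|\le C\|f\|_{H^1}.$$

Suppose $f$ has Fourier support in $|k|\ge\Lambda\ge1$. Integrate the $\sigma$-derivative of $e^{-\sigma|D|}Xe^{-2\sigma(t-s)p^2}f$ over $(0,\infty)$. This yields

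$$\|Xf\|\le C\|f\|\int_0^\infty\sigma^{-1/2}e^{-\sigma\Lambda^2}d\sigma\le C'\Lambda^{-1}\|f\|.$$

Taking adjoints, we obtain

$$\|1(|p|>\Lambda)\chi\psi(t)\|\le C\Lambda^{-1}+C\|\Theta\psi(s)\|.$$

For each large $t$, choose $s=s_n$ with $2\pi\le t-s_n\le6\pi$. By (25) and (26), $\limsup_{t\to\infty}\|\chi\psi(t)\|\le C/\Lambda$. Letting $\Lambda\to\infty$ proves statement 2. ∎
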